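# Primes of the form $ax^2+by^6$ and elliptic curves of prime conductor

Claude

*Autonomous unpublished manuscript*

**Abstract.** Every elliptic curve over $\mathbb Q$ has bad reduction somewhere. It has long been expected that infinitely many curves have as little of it as possible, that is, prime conductor. We prove this, and show that each root number occurs infinitely often among such curves. We also show that there are infinitely many cubic fields of prime discriminant, of either signature.

Both questions lead to the parity problem for a thin polynomial sequence. We prove that $ax^2+by^6$ represents infinitely many primes whenever it is primitive, irreducible and not negative definite. For $x^2+y^6$ this was known only under the assumption that exceptional characters exist. The proof rests on a bilinear estimate for pairs of integer vectors whose determinant is a cube.

## 1. Introduction

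> *…diviser chacune des difficultés que j'examinerais en autant de parcelles qu'il se pourrait…*
> Descartes, *Discours de la méthode*

### 1.1 Conductors and root numbers

Let $E$ be an elliptic curve over $\mathbb Q$. Its conductor is a prime $p$ exactly when its reduction is multiplicative at $p$ and good elsewhere. The root number $W(E)$, that is, the sign in the functional equation of $L(E,s)$, is then $1$ if the reduction is split and $-1$ if it is not. Two questions arise.

1. Are there infinitely many curves of prime conductor?
2. Does each root number occur infinitely often among them?

Since the discriminant of $E$ is essentially that of a cubic polynomial, a third question belongs with these.

3. Are there infinitely many cubic fields of prime discriminant?

Brumer and McGuinness [BM] predict about $X^{5/6}/\log X$ curves of prime conductor up to $X$.

### 1.2 The parity problem

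To answer these questions one looks for primes among the values of $4A^3+27B^2$, or of a close variant. A sieve that knows only how a sequence is distributed in arithmetic progressions cannot tell whether its members have an even or an odd number of prime factors. Helfgott [He] showed that the same difficulty governs the average root number in one-parameter families. In both settings it is overcome by bilinear estimates, and these become harder as the sequence becomes thinner.

Taking $A=\pm y^2$ makes the discriminant a norm from a quadratic field. The price is that only about $X^{2/3}$ values up to $X$ remain.

### 1.3 Previous results

Friedlander and Iwaniec [FI1] proved that $x^2+y^4$, which has about $X^{3/4}$ values up to $X$, represents infinitely many primes. Heath-Brown [HB] did the same for $x^3+2y^3$. Helfgott [He] proved that the Liouville function averages to zero on $x^2+y^4$ and on binary cubic forms.

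Later descendants of [FI1] include [HL], [Me1] and [Xi]. The sequence $x^2+y^6$ is too thin for their treatment of the bilinear sum; see the discussion in [Me2]. Primes of this form were obtained in [FI2] on the hypothesis that infinitely many exceptional characters exist. Merikoski [Me3] obtained primes $ax^2+by^3$ from a conjecture on Hecke eigenvalues along cubic forms. The recent work [GMPP] finds primes $x^2+h$ for almost all $h$ in a short range, but does not reach sets of $h$ as sparse as the perfect powers.

Unconditionally, it was known that infinitely many conductors are almost primes [HJ], and that infinitely many cubic field discriminants have at most three prime factors [TT].

### 1.4 Results

All statements below are unconditional.

**Theorem 1.1.** *Let $a,b$ be coprime integers, not both negative, such that $-ab$ is not a square. Then at least $X^{2/3-o(1)}$ primes $p\le X$ have the form $ax^2+by^6$ with $x\ll X^{1/2}$ and $y\ll X^{1/6}$. In particular, $x^2+y^6$ represents infinitely many primes.*

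**Corollary 1.2.** *For each sign $\pm$, at least $X^{2/3-o(1)}$ primes $p\le X$ are conductors of elliptic curves over $\mathbb Q$ with root number $\pm1$.*

**Corollary 1.3.** *For each sign $\pm$, there are at least $X^{2/3-o(1)}$ primes $p\le X$ such that $\pm p$ is the discriminant of a cubic field. For all of them, the class number of $\mathbb Q(\sqrt{\pm p})$ is divisible by $3$.*

### 1.5 Guide to the text

Section 2 collects standard tools. In section 3 we choose a weight on $y$ and prove the linear estimate. Section 4 proves the bilinear estimate; it opens with a sketch, which the reader may wish to see first. Section 5 deduces Theorem 1.1, and section 6 the corollaries.

## 2. Notation and preliminaries

### 2.1 Notation

Let $X\to\infty$, and put $L=\log X$, $Y=X^{1/6}$,
$$w=e^{(\log L)^2},\qquad \rho=e^{(\log L)^{1/4}},\qquad \kappa=e^{-(\log L)^{1/2}},\qquad \vartheta=\kappa^4 .$$
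We write $U\lesssim V$ for $U\ll\rho^{O(1)}V$. Thus $\log w\lesssim1$, every fixed power of $\rho$ is $\kappa^{-o(1)}$, and $\kappa^{-1}=L^{o(1)}$. A quantity is *negligible* if it is $O(L^{-A})$ for every $A$; for instance, $1/w$ is.

We fix $0<\epsilon<\eta<10^{-4}$ and take $X$ large in terms of them. Implied constants may depend on $a,b,\eta,\epsilon$, except that those in $O_\eta$ and $\ll_\eta$ do not depend on $\epsilon$. In exponents, $c$ is a positive absolute constant.

An integer is *$z$-rough* if it has no prime factor $\le z$. The bracket $[\,\cdot\,]$ is $1$ for a true statement and $0$ for a false one. We write $\|f\|$ for the $\ell^2$ norm, $\hat f(\xi)=\sum_\beta f(\beta)e^{2\pi i\xi\cdot\beta}$, and $\operatorname{ord}\xi$ for the order of $\xi\in\mathbb Q^2/\mathbb Z^2$. For Hermitian matrices, $H\preceq H'$ means that $H'-H$ is positive semidefinite. A function is identified with the corresponding diagonal matrix. Finally, $\mathbb K=\mathbb Q(\sqrt{-ab})$.

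### 2.2 Classical bounds

**(C1)** *The fundamental lemma* [FI3, Ch. 6]. Let $\gamma$ be multiplicative with $0\le\gamma(p)\le\min(2/p,3/4)$. For any set of primes $p\le z$ and any $v\ge2$, there are upper and lower sieve weights $|\lambda_d|\le1$, supported on $d\le z^v$, with $\sum\lambda_d\gamma(d)=(1+O(e^{-v}))\prod_p(1-\gamma(p))$.

**(C2)** If $f$ is multiplicative and $0\le f\le\tau^{O(1)}$, then $\sum_{n\le x}f(n)\ll\frac{x}{\log x}\exp\sum_{p\le x}f(p)/p$. See [HT, Ch. 0].

**(C3)** *The large sieve.* If $f$ is supported in an $N_1\times N_2$ box in $\mathbb Z^2$ and the points $\xi$ are $1/V$-spaced modulo $\mathbb Z^2$, then $\sum_\xi|\hat f(\xi)|^2\ll(N_1+V)(N_2+V)\|f\|^2$.

**(C4)** *The large sieve for quadratic roots* ([FoI]; [BBDT] for general forms):
$$\sum_{D<d\le2D}\ \sum_{a\theta^2+b\equiv0\ (d)}\Big|\sum_{|n|\le N}f(n)e^{2\pi i\theta n/d}\Big|^2\ll(D+N)\|f\|^2 .$$

**(C5)** *The prime number theorem of Hecke and Mitsui* [Mi]. The prime ideals of $\mathbb K$ of norm $\le x$ are equidistributed in sectors and in ray classes to moduli $\le(\log x)^A$, with error $O(x(\log x)^{-A})$, for every $A$.

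We also use Weil's bound for Kloosterman sums.

### 2.3 Lattices

Put $\alpha\wedge\beta=\alpha_1\beta_2-\alpha_2\beta_1$. A *cyclic lattice* of index $m$ is a set $\Lambda=\mathbb Z\beta+m\mathbb Z^2$ with $\beta\in\mathbb Z^2$ primitive. Then $\alpha\in\Lambda$ if and only if $m\mid\alpha\wedge\beta$. There are $m\prod_{p\mid m}(1+1/p)$ such lattices, and every primitive vector lies in exactly one.

If $\beta,\beta'$ are primitive and $m\mid\beta\wedge\beta'$, then $\beta'\equiv\omega\beta \pmod m$ for a unique unit $\omega$, which we write $\beta'/\beta$. We let $\min\Lambda$ be the length of a shortest non-zero vector of $\Lambda$.

**Lemma 2.1.**

1. *A convex region of area $A$ containing the origin holds $O(1+A/m)$ primitive vectors belonging to a given lattice of index $m$.*
2. *For $m\le X$, the sum of $1/\min\Lambda$ over cyclic lattices of index $m$ is $O(L^2\sqrt m)$. If $m$ is also $w$-rough, then $O(R^2)$ of them have $\min\Lambda\le R$.*
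3. *The pairs of primitive vectors with given $v\wedge v'=\Delta\ne0$ and given $v'/v \bmod\Delta$ form one orbit of $\mathrm{SL}_2(\mathbb Z)$.*

*Proof.* For (1), order the vectors in each quadrant by argument. Consecutive ones span, with the origin, non-overlapping triangles of area $\ge m/2$. (Compare [He, §2.2].)

For (2), a vector $v$ with $\gcd(v_1,v_2,m)=j$ lies in at most $j\prod_{p\mid j}(1+1/p)$ cyclic lattices. Sum over $j\mid m$ and over $0<|v|\ll\sqrt m$, respectively $0<|v|\le R$.

For (3), move $v$ to $(1,0)$. Then $v'=(\omega,\Delta)$, and the stabilizer of $v$ shifts $\omega$ by the multiples of $\Delta$. ∎

## 3. The sequence

### 3.1 A weight with divisors of nearly every size

We need a weight under which $y$ splits off a factor of almost any prescribed size. That factor must be spread almost as widely as an unrestricted integer.

By pigeonhole, there is $P\in[w,2w]$ such that the set $\mathcal P$ of primes in $(P,P+P/L]$ has at least $P/L^2$ elements. Put
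$$\ell=\epsilon^3L,\qquad \sigma=1+1/\ell,\qquad \delta=\epsilon^{15},\qquad J=\lfloor1/(10\delta)\rfloor .$$
Let $s$ be maximal with $P^{s+1}\le YX^{-J\delta-3\epsilon}$. Note that $P^{3s}\ge X^{1/10}$ and $L^s=X^{o(1)}$. Take independent random variables as follows:

- $q_0,\dots,q_s$ are uniform on $\mathcal P$;
- $p_1,\dots,p_J$ are primes in $[X^\delta,X^{\delta+\delta^2}]$, with probabilities proportional to $1/p$;
- $\mathbf m$ and $\mathbf n$ are $w$-rough integers, with probabilities proportional to $m^{-\sigma}$ and $\tau(n)n^{-\sigma}$ respectively.

For real $t$, define a measure on the integers by
$$\mathcal M_t(u)=\frac\ell\vartheta\,\mathbb P\big(\mathbf{mn}=u,\ t\le\log\mathbf m\le t+\vartheta,\ \mathbf n\le X^\epsilon\big).$$
We have $\mathbb E\log\mathbf n\le2\ell$, so $\mathbb P(\mathbf n>X^\epsilon)\le2\epsilon^2$. By (C1), the mass of $\mathcal M_t$ lies between positive absolute constants for $\ell\le t\le3\ell$.

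**Lemma 3.1.** *There is $t_0\in[\ell,2\ell]$ such that $\int_0^{2\delta L}\|\mathcal M_{t_0+z}-\mathcal M_{t_0}\|_1\,dz\ll\epsilon^2\delta L$, with an absolute constant.*

*Proof.* We use a second moment of a kind familiar in the theory of divisors [HT]. Dropping the condition $\mathbf n\le X^\epsilon$ changes each $\mathcal M_t$ by $O(\epsilon^2)$ in $\ell^1$. Then $\mathcal M_t(u)=\ell\,\mathbb P(\mathbf{mn}=u)f_u(t)$, where
$$f_u(t)=\vartheta^{-1}\,\mathbb P(t\le\log\mathbf m\le t+\vartheta\mid\mathbf{mn}=u).$$
The Fourier transform of $f_u$ is $\ll|\varphi_u(\xi)|\min(1,1/\vartheta|\xi|)$, where $\varphi_u(\xi)=\mathbb E(\mathbf m^{i\xi}\mid\mathbf{mn}=u)$.

The function $\varphi_u$ is multiplicative in $u$, and $\varphi_p=(2+p^{i\xi})/3$. The law of $u=\mathbf{mn}$ is proportional to $\tau_3(u)u^{-\sigma}$. Comparing Euler products gives
$$\mathbb E|\varphi_u(\xi)|^2\ll\exp\Big(-\frac43\sum_{p>w}\frac{1-\cos(\xi\log p)}{p^\sigma}\Big)\ll\Big|\frac{\zeta_w(\sigma+i\xi)}{\zeta_w(\sigma)}\Big|^{4/3},$$
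where $\zeta_w$ is the zeta function without its factors at $p\le w$. This is $\ll\min(1,(\ell|\xi|)^{-4/3})$ for $|\xi|\le1/\log w$, and $\ll L^{-4/3+o(1)}\log^2(2+|\xi|)$ otherwise.

By Plancherel, for $0\le z\le2\delta L$,
$$\mathbb E\int|f_u(t+z)-f_u(t)|^2\,dt\ll\ell^{-1}(z/\ell)^{1/3}+L^{-4/3+o(1)}\ll\epsilon^4/\ell .$$
Cauchy's inequality gives $\int_\ell^{2\ell}\|\mathcal M_{t+z}-\mathcal M_t\|_1\,dt\ll\epsilon^2\ell$. Now integrate over $z$ and choose $t_0$. ∎

Let $u$ be distributed according to $\mathcal M_{t_0}$. Let $p_0$ be a uniformly chosen prime in $(Y_1,2Y_1]$, where $Y_1=Y/(P^{s+1}p_1\cdots p_Ju)$. Thus $X^\epsilon\le p_0\le X^{4\epsilon}$. Our weight $g$ is the resulting distribution of
$$y=q_0\cdots q_s\,p_0p_1\cdots p_J\,u .$$
It is supported on $w$-rough integers in $[Y,4Y]$, and $\|g\|_1\asymp1$. Each $y$ has at most $L^{O(s)}\tau(y)$ factorizations of this shape, each of weight at most $L^{O(s)}\tau(y)/y$. Hence
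$$\|g\|_\infty\le Y^{-1+o(1)} .\tag{3.1}$$

Now let $X^\epsilon\le Z\le X^{1/10}$. Define $j\in[0,J]$ by $\delta L\le\log Z-t_0-j\delta L<2\delta L$, and put
$$h(y)=\frac\ell\vartheta\,\mathbb P(\mathbf m\,p_1\cdots p_j=y)\,[Z\le y\le e^\vartheta Z],\qquad y'=q_1\cdots q_s\,p_{j+1}\cdots p_J\,\mathbf n\,p_0 .$$
Here $p_0$ is instead uniform among the primes in $(Y_2,2Y_2]$, where $Y_2=Y/(P^{s+1}Zp_{j+1}\cdots p_J\mathbf n)$. Thus $y'\asymp Y/PZ$. Write $\mathbb E'$ for the expectation over $y'$ with the factor $[\mathbf n\le X^\epsilon]$ inserted. Let $g_Z$ be the distribution of $y'q_0y$, where $y$ has weight $h$:
$$\sum_y g_Z(y)f(y)=\mathbb E'\,\mathbb E_{q_0}\sum_yh(y)f(y'q_0y).$$

**Lemma 3.2.** *We have $\int_{X^\epsilon}^{X^{1/10}}\|g-g_Z\|_1\,dZ/Z\ll\epsilon^2L$, with an absolute constant. Moreover:*

1. *$h$ is supported on $w$-rough integers, $\|h\|_1\ll1$, and $\|h\|_\infty\lesssim1/(\vartheta Z)$.*
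2. *Let $d\le\exp(L^{1/5})$. On any interval, $h$ is equidistributed, with error $O(e^{-\sqrt L})$, among the classes modulo $d$ not divisible by any prime $p\mid d$ with $p\le w$.*

*Proof.* Given $p_1,\dots,p_j$, the restriction in $h$ says that $t\le\log\mathbf m\le t+\vartheta$, where $t=\log(Z/p_1\cdots p_j)\in[t_0,t_0+2\delta L]$. Then $Y_1/Y_2=1+O(\vartheta)$, so the two laws of $p_0$ differ by $O(\vartheta)$. Therefore
$$\|g-g_Z\|_1\le\mathbb E\|\mathcal M_t-\mathcal M_{t_0}\|_1+O(\vartheta).$$
By Lemma 3.1, each of the $O(1/\delta)$ values of $j$ contributes $O(\epsilon^2\delta L)$ to the integral.

In (1), each $y$ arises from $O(1)$ tuples $(p_i)$, each with probability $\ll(\log w)/(\ell y)$. For (2), fix the $p_i$ and apply (C1) to the variable $\mathbf m\ge X^{\epsilon^3}$. ∎

### 3.2 The linear estimate

Fix a smooth, compactly supported $W_0\ge0$ of integral $1$ such that $az^2+bt^6>0$ for $z$ in its support and $1\le t\le4$. Define
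$$c_n=\frac1{\|g\|_1\sqrt X}\sum_{\substack{ax^2+by^6=n\\ \gcd(x,y)=1}}g(y)\,W_0\Big(\frac x{\sqrt X}\Big),\qquad \gamma(d)=\frac{\#\{\theta\bmod d:\ a\theta^2+b\equiv0\}}d .$$
The sequence is supported on $n\asymp X$, and $c_n\le X^{-2/3+o(1)}$ by (3.1). Since $a$ and $b$ are coprime, $\gamma(p)\le2/3$ for all $p$. The product $\mathfrak S=\prod_p(1-\gamma(p))(1-1/p)^{-1}$ converges to a positive number.

**Lemma 3.3.**

1. *The omitted pairs, those with $\gcd(x,y)>1$, would contribute a negligible amount to $\sum_n c_n\tau(n)^C$, for any fixed $C$.*
2. *The sum $\sum_{d\le X^{0.65}}\big|\sum_{d\mid n}c_n-\gamma(d)\big|$ is negligible.*
3. *The sum of $c_n$ over those $n$ divisible by some $p^2$ with $p>X^\eta$ is negligible.*

*Proof.* (1) These pairs have total weight $O(L/w)$. Apply Cauchy's inequality and the bound $\sum_xW_0(x/\sqrt X)\tau(ax^2+by^6)^{2C}\ll\sqrt XL^{O(1)}$. That bound follows in the usual way from $\tau(n)^{2C}\ll\sum_{d\mid n,\,d\le n^{1/4}}\tau(d)^{O(1)}$.

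(2) We argue as in [FoI]. By (1), we may count instead the pairs with $x\equiv\theta y^3\pmod d$, summed over the roots $\theta$. Apply Poisson summation in $x$. The zero frequency gives $\gamma(d)$. For $D<d\le2D$, only frequencies $0<|j|\le DX^{-1/2+o(1)}$ remain, each contributing
$$e^{2\pi i\theta jy^3/d}\int_{|t|\ll1/D}W_0(td)\,e^{-2\pi ijt\sqrt X}\,dt .$$
Apply Cauchy's inequality and (C4) to the sequence indexed by $jy^3\ll DX^{o(1)}$. By (3.1), the total is at most
$$X^{o(1)}D^{-1}\cdot D^{1/2}\cdot D^{1/2}(DX^{-1/2}Y^{-1})^{1/2}=X^{o(1)}(D/X^{2/3})^{1/2}.$$

(3) For $p\le X^{0.3}$, use (2). Otherwise $n=kp^2$ with $k\ll X^{0.4}$. For given $k$ and $y$, the equation $ax^2-kp^2=-by^6$ has $X^{o(1)}$ solutions in our range. ∎

## 4. The bilinear condition

### 4.1 Statement

Let $Q$ be a fixed primitive binary quadratic form of discriminant $-4ab$. Call a vector $\alpha$ *$z$-sifted* if it is primitive and every prime factor $p\le z$ of $Q(\alpha)$ divides $2ab$. Let
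$$X^{2/5+4\epsilon}\le N\le X^{1/2-\epsilon},\qquad r=\sqrt X/N .\tag{4.1}$$
We consider functions $F,G:\mathbb Z^2\to\mathbb C$ satisfying three axioms. The constants in the first two do not depend on $\epsilon$.

- **(A1)** $F$ is supported on $X^\eta$-sifted vectors with $|\alpha|\ll r\sqrt N$, and $F\ll L$.
- **(A2)** $G$ is supported on $w$-sifted vectors with $|\beta|\asymp\sqrt N$, and $G(\beta)\ll L\,[\beta\text{ is }X^\eta\text{-sifted}]+\log w$.
- **(A3)** For every $A$, the sum of $G$ over the intersection of a rectangle with a residue class to a modulus $\le L^A$ is $O_A(NL^{-A})$.

For a weight $f$, put
$$\mathcal B(f)=\sum_yf(y)\sum_{\alpha\wedge\beta=y^3}F(\alpha)G(\beta).$$

Fix a $w$-rough $y\le X$ and a vector $\beta$ in the support of $G$. Then $\alpha$ runs over $O(r)$ consecutive points of a line. For $p\nmid2abyQ(\beta)$, the polynomial $Q(\alpha)$ has $p\gamma(p)$ roots modulo $p$ on this line. The upper-bound sieve therefore gives the first of the trivial bounds
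$$\sum_{\alpha:\ \alpha\wedge\beta=y^3}|F(\alpha)|\ll_\eta r/\epsilon,\qquad \sum_\beta|G(\beta)|\ll_\eta N,\tag{4.2}$$
and the second follows by sieving in the plane.

**Proposition 4.1.** *If $r\kappa^{-5}\le Z\le2r\kappa^{-5}$, then $\mathcal B(g_Z)\ll\sqrt X/\rho$.*

**Corollary 4.2.** *Let $N$ run over the powers of $2$ satisfying (4.1), with one pair $F,G$ for each $N$ and uniform constants in the axioms. Then $\sum_N|\mathcal B(g)|\ll_\eta\epsilon L\sqrt X$.*

*Proof of the corollary.* By Lemma 3.2, we can choose the values $Z=Z(N)$ so that $\sum_N\|g-g_Z\|_1\ll\epsilon^2L$. By (4.2), $\mathcal B(g-g_Z)\ll_\eta\epsilon^{-1}\sqrt X\,\|g-g_Z\|_1$. ∎

For the rest of this section $Z$ is as in Proposition 4.1, $q=q_0$, and
$$D=y'^3,\qquad K=Z^3/r\asymp Z^2\kappa^{-5},\qquad B=(P^3K)^{1/2}.$$
Thus $DB^2\asymp N$ and $rB^2=(PZ)^3$.

### 4.2 Sketch

This subsection is only motivation. Ignore $q$ for the moment.

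If $y'^3\mid\alpha\wedge\beta$, both vectors lie in one cyclic lattice of index $D$, and we work inside it. There each $\alpha$ has about $Z/r$ partners $\beta$. Cauchy's inequality leads, as in [FI1], to a congruence modulo a determinant, namely $y_2^3\equiv\omega y_1^3\pmod k$ with $k\approx K$ and $y_i\approx Z$. On average it has $r/Z$ solutions.

We need both $Z/r$ and the number of solutions to be large. At $Z\approx r$ we fail only narrowly, and the weight $g$ lets us choose such a $Z$ for nearly every $N$.

When $\omega$ is a cube, it typically has $L^c$ cube roots. Averaging over them, as Hooley [Ho] did for roots of polynomial congruences, gains the room we lack (§4.3). The main term involves cubic characters. Those of very large conductor are small in absolute value, and the others yield to the large sieve once $y'$ has been removed prime by prime (§4.4).

A gain of $L^c$ cannot pay for the sparseness of $F$ and $G$, which would cost $L^2$. However, in a reduced basis the bilinear form has the same matrix in every lattice, whereas the sifted set is in random position (§4.5). The extra factor $q$ ensures that this matrix has few large singular values. On the corresponding vectors, sifted functions behave like bounded ones. This use of a sieve majorant is in the spirit of Green and Tao [GT].

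### 4.3 Cube roots

For a unit $\omega$ modulo $k$, let
$$R(k,\omega)=\sum_{\substack{\gcd(y_1,y_2)=1\\ y_2^3\equiv\omega y_1^3\ (k)}}h(y_1)h(y_2),\qquad R_0(k,\omega)=\frac{\|h\|_1^2}{\phi(k)}\,\#\{\theta\bmod k:\theta^3\equiv\omega\}.$$

**Lemma 4.3.** *If $K_1=Z^2L^{o(1)}$, then $\sum_{K_1<k\le2K_1}\sum_\omega|R-R_0|\ll K_1L^{-c}$.*

*Proof.* Let $\mathcal Q$ be the set of primes $p\equiv1\pmod3$ with $w<p\le\exp(L^{1/20})$, and let $\Sigma=\sum_{p\in\mathcal Q}1/p\sim\frac1{40}\log L$. Write $k=k_1k_2$, where $k_1$ is the product of the primes of $\mathcal Q$ dividing $k$. Let $\Omega(k_1)$ be their number.

Apply (C2) to $z^{\Omega(k_1)}$ with $z=0.95$ and $z=2$. It shows that all but $O(K_1L^{-c})$ values of $k$ satisfy
$$\gcd(k_1,k_2)=1,\qquad 0.95\,\Sigma\le\Omega(k_1)\le2\Sigma .$$
Each $k$ contributes $O(1)$, so we assume these conditions. In particular $k_1\le\exp(L^{1/10})$.

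For a unit $\theta$, let $U(\theta)$ be the sum of $h(y_1)h(y_2)$ over coprime $y_1,y_2$ with $y_2\equiv\theta y_1\pmod k$. Let $\zeta$ range over the $3^{\Omega(k_1)}$ cube roots of unity modulo $k$ that are $1$ modulo $k_2$. Since $R(k,\omega)=\sum_{\theta^3=\omega}\mathbb E_\zeta U(\zeta\theta)$, the contribution of $k$ is at most $(kV)^{1/2}$, where
$$V=\sum_\theta\Big(\mathbb E_\zeta U(\zeta\theta)-\frac{\|h\|_1^2}{\phi(k)}\Big)^2=\mathbb E_\zeta\sum_\theta U(\theta)U(\zeta\theta)-\frac{\|h\|_1^4+O(L^2/w)}{\phi(k)} .\tag{4.3}$$
We used here that $\sum_\theta U(\theta)=\|h\|_1^2+O(L^2/w)$, by Lemma 3.2(1).

Let $W_1\ge0$ be smooth, supported in $[1/2,3]$, and equal to $1$ on $[1,2]$. Fix $k_1$. As $V\ge0$, we may sum $W_1(k/K_1)V$ over *all* $k_2$ prime to $k_1$. There is a constant $I$ such that
$$\sum_e\frac{W_1(t/e)}{\phi(e)}=I+O(\min(1,t^{-1/2})),\qquad \sum_{k_2}\frac{W_1(k_1k_2/K_1)}{\phi(k_2)}=I+O(L/w).\tag{4.4}$$
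It is the mean value of $n/\phi(n)$ times $\int W_1(t)\,dt/t$.

The sum $\sum_\theta U(\theta)U(\zeta\theta)$ counts quadruples of units with $y_1y_4\equiv\zeta y_2y_3\pmod k$ and $\gcd(y_1,y_2)=\gcd(y_3,y_4)=1$. Put $\Delta=y_1y_4-y_2y_3$. If $\Delta=0$, then $\zeta=1$ and $(y_1,y_2)=(y_3,y_4)$. Summed over $k_2$, these terms give $\ll\|h\|^4K_1/k_1\le L^{o(1)}/k_1$.

If $\Delta\ne0$, put $k_0=\gcd(\zeta-1,k_1)$ and write $|\Delta|=k_0k_2e$. We sum over $e\le k_1L$ instead of $k_2$. For an upper bound we keep only the conditions
$$\gcd(y_i,k_1)=1,\qquad y_1y_4\equiv\zeta y_2y_3\pmod{k_1},\qquad k_0e\mid\Delta .$$

Among the classes modulo $k_1e$ allowed in Lemma 3.2(2), the proportion satisfying these conditions is at most $1/(\phi(k_1)\phi(e))$. This is checked prime by prime. For units, $y_1y_4/y_2y_3$ is uniformly distributed. For unrestricted classes modulo $p^i$, the determinant vanishes with probability less than $p^{-i}(1+1/p)<1/\phi(p^i)$.

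By Lemma 3.2(2) and partial summation, the terms with $\Delta\neq0$ thus give at most
$$\frac1{\phi(k_1)}\sum_{y_1,\dots,y_4}h(y_1)\cdots h(y_4)\sum_e\frac{W_1(t/e)}{\phi(e)}+O(e^{-L^{1/3}}),\qquad t=\frac{k_1|\Delta|}{k_0K_1}.$$
This is always $O(1/k_1)$. If $\zeta\ne1$, then $k_1/k_0>w$. In that case $t\ge\sqrt w$ unless $|\Delta|<K_1/\sqrt w$, and such quadruples have total weight at most $L^{o(1)}/\sqrt w$. By (4.4), the main term then cancels the one subtracted in (4.3). Hence
$$\sum_{k_2}W_1(k/K_1)V\ll\frac{L^{o(1)}3^{-\Omega(k_1)}+w^{-1/4}}{k_1}.$$
Since $\sum1/k_1\le e^\Sigma$ and $3^{0.95}>e^{1.04}$, we obtain $\sum_kV\ll L^{-c}$. Cauchy's inequality completes the proof. ∎

Let $\sum^*_{\chi\,(f)}$ denote a sum over the primitive characters modulo $f$ with $\chi^3=1$, and let $n_3(f)$ be their number. Truncating the expansion of $R_0$ gives
$$R_1(k,\omega)=\frac{\|h\|_1^2}k\sum_{\substack{e\mid k\\ e\le P}}\frac{\mu^2(e)}{\phi(e)}\sum_{\substack{f\mid k\\ f\le K/P^{12}}}\ \sideset{}{^*}\sum_{\chi\,(f)}\chi(\omega).$$

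**Lemma 4.4.** *Lemma 4.3 holds with $R_1$ in place of $R_0$.*

*Proof.* Without the truncations, $R_1$ would equal $R_0$. By orthogonality, the mean of $|\sum^*_{\chi\,(f)}\chi(\omega)|$ over $\omega$ is at most $n_3(f)^{1/2}$. Since $n_3(p)=2\,[p\equiv1\ (3)]$, (C2) gives $\sum_{f\le x}n_3(f)^{1/2}\ll x(\log x)^{-1/4}$. So the conductors $f>K/P^{12}$ contribute $O(K_1L^{-1/4}\log P)$. The terms with $e>P$ contribute $K_1L^{O(1)}/P$. ∎

### 4.4 Sums over lattices

For $\chi$ primitive modulo $f$, and $f\mid m$, put
$$\Phi(m,\chi)=\frac m{N^2}\sum_{m\mid\beta\wedge\beta'}\overline{G(\beta)}G(\beta')\chi(\beta'/\beta)=\frac m{N^2}\sum_\Lambda\Big|\sum_\beta G_\Lambda(\beta)\Big|^2 .$$
Here $\Lambda=\mathbb Z\beta_\Lambda+m\mathbb Z^2$ runs over the cyclic lattices of index $m$, and $G_\Lambda(\beta)=[\beta\in\Lambda]\,G(\beta)\chi(\beta/\beta_\Lambda)$.

**Lemma 4.5.**

1. *$\Phi(m,\chi)\le N^{-2}\sum_{f\mid\operatorname{ord}\xi\mid m}|\hat G(\xi)|^2$.*
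2. *Let $p\le P_1$ be a random prime taking no value with probability above $\varpi$. If $mP_1^{12}\le N$, then $\mathbb E\,\Phi(mp^3,\chi)\le\Phi(m,\chi)+O(L^4\varpi)$.*
3. *For $V\le\sqrt N$, we have $\sum_{V<\operatorname{ord}\xi\le2V}|\hat G(\xi)|^2\ll L^2N(N+V^2\sqrt N)$.*

*Proof.* (1) Detecting $\beta'\equiv\omega\beta$ by additive characters gives
$$\Phi(m,\chi)=\frac1{mN^2}\sum_{\omega\in(\mathbb Z/m)^*}\chi(\omega)\sum_{\operatorname{ord}\xi\mid m}\hat G(\xi)\overline{\hat G(\omega\xi)} .$$
The sum over $\omega$ vanishes unless $f\mid\operatorname{ord}\xi$. Apply Cauchy's inequality to the remaining $\xi$.

(2) Identify each $\Lambda$ with $\mathbb Z^2$ by a reduced basis. Apply the argument for (1) to $G_\Lambda$, with modulus $p^3$ and trivial character. Separating the zero frequency, we get
$$\Phi(mp^3,\chi)\le\Phi(m,\chi)+\frac m{N^2}\sum_\Lambda\ \sum_{1\ne\operatorname{ord}\xi\mid p^3}|\hat G_\Lambda(\xi)|^2 .$$
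As $p$ varies, these frequencies are distinct and $P_1^{-6}$-spaced. The constant in (C3) is $\ll N/m+P_1^6\sqrt N/\min\Lambda+P_1^{12}$. By Lemma 2.1(1), $\|G_\Lambda\|^2\ll L^2N/m$. Now sum over $\Lambda$, using Lemma 2.1(2).

(3) Let $\xi$ and $\xi'$ have orders $o,o'\in(V,2V]$ and lie within $N^{-1/2}$ of each other. Given $\xi$, the order $o'$ determines $\xi'$ up to $O(1)$ choices, and $o'\xi$ lies within $O(V/\sqrt N)$ of $\mathbb Z^2$. The points $o'\xi$ are distinct modulo $\mathbb Z^2$. They belong to the lattice $\mathbb Z\xi+\mathbb Z^2$, which has covolume $1/o$ and minimum at least $1/o$. So $\xi$ has $O(1+V^2/\sqrt N)$ such neighbours. Split the frequencies into that many well-spaced sets and apply (C3). ∎

**Lemma 4.6.** *Write $d=\operatorname{lcm}(e,f)$. The following quantity is negligible:*
$$\mathbb E'\,\mathbb E_q\sum_{e\le P}\ \sum_{f\le K/P^{12}}\ \sideset{}{^*}\sum_{\chi\,(f)}\frac{\Phi(Dq^3d,\chi)}{\phi(e)\,d}.$$

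*Proof.* We have $Dq^3d\ll N/P^{11}$. So Lemma 4.5(2) removes $q_0,\dots,q_s$ from the modulus, one at a time. The modulus is then below $NX^{-1/10}$, and the same lemma removes $p_0$, and then $p_{j+1},\dots,p_J$. The total error is $L^{O(1)}/w$.

By Lemma 4.5(1), what remains is at most $N^{-2}\sum_\xi\psi(\operatorname{ord}\xi)|\hat G(\xi)|^2$, where
$$\psi(o)=\sum_{e\le P}\ \sum_{f\mid o,\ f\le K}\frac{n_3(f)}{\phi(e)\,d}\ \mathbb P(o\mid d\mathbf n^3,\ \mathbf n\le X^\epsilon).$$
Clearly $\psi(o)\le X^{3\epsilon+o(1)}/o$, and $\psi(o)=0$ for $o>KX^{4\epsilon}$.

We also have $\psi(o)\ll Lo^{-1/10}$. This is clear for the terms with $d>\sqrt o$. In the other terms, $\mathbf n$ must be a multiple of a certain divisor $o'\ge o^{1/6}$ of $o$, which has probability at most $\tau(o')/o'$.

The orders $o\le L^A$ contribute a negligible amount, by (A3). By Lemma 4.5(3), the orders $L^A<o\le N^{1/4}$ contribute $L^{O(1)-A/10}$, and the larger ones contribute $X^{7\epsilon+o(1)}K/\sqrt N$. Finally, $K/\sqrt N=X^{1+o(1)}N^{-5/2}\le X^{-10\epsilon+o(1)}$ by (4.1). Since $A$ is arbitrary, we are done. ∎

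### 4.5 The sieve in a random basis

Fix $y'$. Then $D$ is $w$-rough and $X^{1/10}\le D\le X$. Call a cyclic lattice of index $D$ *round* if $\min\Lambda\ge\sqrt D/\rho$. By Lemma 2.1(2), all but $O(D/\rho^2)$ of them are round.

Write each round lattice as $M\mathbb Z^2$, with $\det M=D$ and all entries $O(\rho\sqrt D)$. Exchanging the columns and changing a sign if necessary, we may assume that $|M_{21}|\gg\sqrt D/\rho$.

Give every integer matrix of determinant $D$ the weight
$$W_2(M_{11}/\sqrt D)\,W_2(M_{22}/\sqrt D)\,W_3(M_{21}/\sqrt D).$$
Here $W_2$ and $W_3$ are smooth cutoffs, equal to $1$ for $|t|\le\rho^2$ and for $\rho^{-2}\le|t|\le\rho^2$ respectively, and supported within a factor $2$ of those ranges. Our chosen bases have weight $1$.

**Lemma 4.7.** *The total weight is $\gg D$ and $\lesssim D$. Let $e\le D$ be prime to $D$. Then all classes modulo $e$ of determinant $D$ have the same weight, up to $O(eD^{3/4+o(1)})$.*

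*Proof.* Let the class be that of $M^0$. Fix $M_{21}=z\equiv M^0_{21}\pmod e$. The conditions on the diagonal entries are
$$M_{11}\equiv M_{11}^0,\quad M_{22}\equiv M^0_{22}\pmod e,\qquad M_{11}M_{22}\equiv D+M^0_{12}z\pmod{ze}.$$
Write $|z|=z_1z_2$ with $z_1\mid e^\infty$ and $\gcd(z_2,e)=1$. There are exactly $z_1$ solutions modulo $z_1e$. Modulo $z_2$, the exponential sums over the solutions have the form
$$\sum_{xx'\equiv D\ (z_2)}e^{2\pi i(jx+j'x')/z_2}=\sum_{d\mid\gcd(D,j',z_2)}d\,S(j,\,j'D/d^2;\,z_2/d),$$
where $S$ is a Kloosterman sum. By Weil's bound, this is at most $z_2^{1/2+o(1)}\gcd(D,z)\gcd(j,j',z_2)^{1/2}$.

Apply Poisson summation in $M_{11}$ and $M_{22}$. Only frequencies up to $eD^{o(1)}$ matter. The non-zero ones contribute
$$\ll D^{o(1)}e^{1/2}\sum_z|z|^{1/2}z_1^{1/2}\gcd(D,z)\ll eD^{3/4+o(1)} .$$
The zero frequency contributes
$$\frac D{e^2}\Big(\int W_2\Big)^2\sum_{z\equiv M^0_{21}\ (e)}\frac{f(z)}{|z|}\,W_3\Big(\frac z{\sqrt D}\Big),\qquad f(z)=\frac{\#\{xx'\equiv D\ (z_2)\}}{z_2}.$$

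Write $f=1*f'$. The function $f'$ is multiplicative and supported on integers prime to $e$. If $p\nmid De$, then $f'(p)=-1/p$, and $f'$ vanishes at higher powers of $p$. If $p\mid D$, then $|f'(p^i)|\le[p^{i-1}\mid D]$. Hence the sum over $z$ is
$$\frac1e\sum_d\frac{f'(d)}d\int W_3(t)\frac{dt}{|t|}+O(D^{-1/2+o(1)}),$$
whose main term does not depend on $M^0$. The case $e=1$ gives the upper bound for the total weight. The round lattices give the lower bound. ∎

We normalize the weights to a probability measure, so that $M$ is random. Let $C_0$ be a large absolute constant. Take upper sieve weights $\lambda_d$ of level $X^{1/1000}$ for the primes $p\nmid D$ that split in $\mathbb K$ and satisfy $P^{C_0}<p\le X^\eta$. Use the density $\gamma'(p)=2/(p+1)$. Define
$$\nu(\alpha)=\frac12+\frac12\cdot\frac{\sum_{d\mid Q(\alpha)}\lambda_d}{\sum_d\lambda_d\gamma'(d)} .$$
Then $\nu\ge1/2$, and $\nu\gg L/\log P$ on $X^\eta$-sifted vectors. Hence
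$$|F|\lesssim\nu,\qquad |G|\lesssim\nu .\tag{4.5}$$

**Lemma 4.8.** *Let $\mathcal S$ be a set of primitive vectors of length at most $X$. Then $\mathbb E\,\nu(Mv)\ll1$ for $v\in\mathcal S$.*

*Let $\Pi$ be a fixed orthogonal projection on $\ell^2(\mathcal S)$, of rank at most $P^{C_0-3}$ and with diagonal entries at most $P^{-C_0}$. Then, outside an event of probability $1/P$, every function $\varphi$ on $\mathcal S$ satisfies*
$$\|\Pi\varphi\|^2\le2\sum_v|\varphi(v)|^2/\nu(Mv).$$

*Proof.* By Lemma 4.7, we may compute first and second moments as if $M$ were uniform modulo each $\operatorname{lcm}(d,d')$. The total error is $O(X^{-1/100})$.

In this model, different primes are independent, and $p\mid Q(Mv)$ has probability $\gamma'(p)$. So $\nu(Mv)$ has mean $1$. The probability that $p$ divides both $Q(Mv)$ and $Q(Mv')$ is $O(p^{-2})$ if $p\nmid v\wedge v'$, and $O(p^{-1})$ otherwise.

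Only pairs $d,d'$ with a common prime factor contribute to the covariance of $\nu(Mv)$ and $\nu(Mv')$. That factor exceeds $P^{C_0}$. So the covariance is $O(L^{O(1)}P^{-C_0})$ for $v'\ne\pm v$, and $L^{O(1)}$ in any case. Writing $\nu_M(v)=\nu(Mv)$, we obtain
$$\mathbb E\operatorname{tr}\big(\Pi(\nu_M-1)\Pi\big)^2=\sum_{v,v'}|\Pi(v,v')|^2\,\mathbb E(\nu_M(v)-1)(\nu_M(v')-1)\ll L^{O(1)}P^{-3}.$$
Outside an event of probability $1/P$, the operator $\Pi\nu_M\Pi$ thus has norm at most $2$. Then $\Pi\nu_M^{1/2}$ has norm at most $\sqrt2$. Apply it to $\nu_M^{-1/2}\varphi$. ∎

### 4.6 Proof of Proposition 4.1

**Step 1: passing to lattices.** Given $y'$, each pair $\alpha,\beta$ in $\mathcal B(g_Z)$ lies in a unique cyclic lattice $\Lambda$ of index $D$. Sieving in $\Lambda$ with level $X^{\epsilon/5}$ gives
$$\sum_{\beta\in\Lambda}|G(\beta)|\ll\frac ND\log w+\frac{X^{\epsilon/2}\sqrt N}{\min\Lambda}.$$
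Use Lemma 2.1(2), the bound (4.2), and $\sqrt{N/D}\gg X^\epsilon$. They show that the lattices that are not round contribute $O(\sqrt X\rho^{-2}\log w)$, which is acceptable.

Let $\mathcal U$ and $\mathcal V$ be the sets of primitive vectors with $|u|\le\rho^2rB$ and with $\rho^{-2}B\le|v|\le\rho^2B$ respectively. Define matrices on $\mathcal U\times\mathcal V$ by
$$T_q(u,v)=\sum_yh(y)\,[u\wedge v=(qy)^3],\qquad T=\mathbb E_qT_q .$$
They do not depend on $y'$ or $\Lambda$. Put $F_M(u)=F(Mu)$ and $G_M(v)=G(Mv)$. A round lattice $M\mathbb Z^2$ then contributes $\sum_uF_M(u)\,(TG_M)(u)$.

Fix a value $u\wedge v\asymp rB^2$. Then each $v$ has $\lesssim r$ partners $u$, and each $u$ has $\lesssim1$ partners $v$. Consequently
$$T(u,v)\le\frac{L^4}{PZ},\qquad \sum_uT(u,v)\lesssim r,\qquad \sum_vT(u,v)\lesssim1 .\tag{4.6}$$
In particular, the diagonal entries of $T^*T$ are negligible. Let $T_2$ be its off-diagonal part.

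**Step 2: a mean square.** We claim that, for every $v\in\mathcal V$,
$$\sum_{v'}T_2(v,v')^2\le P^{O(1)}B^{-2}.\tag{4.7}$$

Suppose that $u\wedge v=t_1^3$ and $u\wedge v'=t_2^3$, with $t_i\asymp PZ$ positive and $v\ne v'$. Then $\Delta=v\wedge v'\ne0$, and $u=(t_2^3v-t_1^3v')/\Delta$. The bound on $|u|$ confines $t_2/t_1$ to an interval of length $\lesssim|\Delta|/B^2$.

Let $e=\gcd(t_1,t_2)$. Since $u$ is primitive, $\Delta=e^3k$ for an integer $k$, and
$$(t_2/e)^3\equiv(v'/v)(t_1/e)^3\pmod k .$$
So the primitive vector $(t_1,t_2)/e$ lies in one of at most $\tau(k)^2$ lattices of index $|k|$. It also lies in a triangle with a vertex at the origin and area $\lesssim(PZ/e)^2|\Delta|/B^2\le e|k|$. By Lemma 2.1(1),
$$T_2(v,v')\lesssim\Big(\frac{L^4}{PZ}\Big)^2\tau(\Delta)^2\sum_{e^3\mid\Delta}e .$$
For fixed $v$, each $\Delta$ arises from $\lesssim1$ vectors $v'$, and $|\Delta|\lesssim B^2$. The mean square of $\tau(\Delta)^2\sum_{e^3\mid\Delta}e$ is $L^{O(1)}$. This proves (4.7).

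**Step 3: the main term of $T^*T$.** Let $W\ge0$ be a smooth radial cutoff, equal to $1$ for $|u|\le\rho^2rB$ and supported in twice that disc. On $\mathcal V\times\mathcal V$, put
$$\Gamma_q(v,v')=[q^3\mid v\wedge v']\sum_{y_1,y_2}h(y_1)h(y_2)\sum_{u\in\mathbb Z^2}W(u)\,[u\wedge v=(qy_1)^3,\ u\wedge v'=(qy_2)^3].$$
The quadratic form of $\Gamma_q$ is a sum of squares, indexed by $u$ and by a cyclic lattice of index $q^3$. The partners of a primitive $u$ all lie in one such lattice. Hence $T_q^*T_q\preceq\Gamma_q$, and by convexity $T^*T\preceq\mathbb E_q\Gamma_q$.

Let $W_4$ be smooth with values in $[0,1]$, equal to $0$ on $[0,1]$ and to $1$ on $[2,\infty)$. If $v\wedge v'=q^3k$ with $k$ a non-zero integer, put
$$E_q(v,v')=W\Big(\frac{Z^3(v-v')}k\Big)\,W_4\Big(\frac{|k|}{\kappa K}\Big)\,R_1(|k|,v'/v).$$
Otherwise put $E_q(v,v')=0$. This matrix is real and symmetric. We claim that
$$\sum_{v,v'}|\Gamma_q(v,v')-E_q(v,v')|\lesssim\kappa B^2 .\tag{4.8}$$

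The terms of $\Gamma_q$ with $v\wedge v'=0$ have $v=v'$, and $\Gamma_q(v,v)\lesssim r\|h\|_\infty\lesssim r/(\vartheta Z)\le\kappa$. For $k\ne0$ we have $|k|\lesssim K$ and
$$\Gamma_q(v,v')=\sum_{y_2^3\equiv(v'/v)y_1^3\ (k)}h(y_1)h(y_2)\,W\Big(\frac{y_2^3v-y_1^3v'}k\Big).$$

By Lemma 2.1(3), the data $y_1$, $y_2$, $k$ and $v'/v\bmod q^3k$ determine the triple $(u,v,v')$ up to $\mathrm{SL}_2(\mathbb Z)$. Only $\lesssim1$ members of an orbit occur. Indeed, $u/r$ and $v$ have length $\lesssim B$ and determinant $\asymp B^2$, so a matrix carrying one member to another has norm $\lesssim1$.

Given $y_1,y_2,k$, there are at most $q^3\gcd(k,e^3)$ possible values of $v'/v$, where $e=\gcd(y_1,y_2)$. Also,
$$\sum_{e>1}h(y_1)h(y_2)\tau(e^3)\le L^{O(1)}/w ,$$
the sum being over pairs $y_1,y_2$. So the terms with $|k|\le2\kappa K$ or $e>1$ contribute $\lesssim P^3\kappa K=\kappa B^2$. We may therefore restrict to coprime $y_1,y_2$ and insert the factor $W_4$.

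For $|k|\ge\kappa K$, each value of $(k,\ v'/v\bmod k)$ comes from $\lesssim P^3\kappa^{-2}$ pairs $v,v'$. This is because a matrix carrying one pair to another in the same orbit has norm $\lesssim\kappa^{-1}$.

Replacing each $y_i$ by $Z$ changes $W$ by $\lesssim\vartheta/\kappa$. The total cost is $\lesssim\vartheta\kappa^{-3}P^3K=\kappa B^2$. The sum over $y_1,y_2$ is now $R(|k|,v'/v)$. By Lemma 4.4, replacing it by $R_1$ costs $\lesssim\kappa^{-2}L^{-c}B^2$. This proves (4.8).

**Step 4: sifted coefficients.** Put $E=\mathbb E_qE_q$, $H=T_2-E$, and
$$\Theta(v)=\kappa+\mathbb E_q\sum_{v'}|\Gamma_q(v,v')-E_q(v,v')| .$$
Then $\sum_v\Theta(v)\lesssim\kappa B^2$ and $H\preceq\mathbb E_q(\Gamma_q-E_q)\preceq\Theta$. Since $|E_q|\le L^{O(1)}\tau(k)^2/K$, the bound (4.7) also holds for $H$.

Let $\Pi_1$ be the projection onto the eigenvectors of $\Theta^{-1/2}H\Theta^{-1/2}$ with eigenvalue above $L^{-10}$. All eigenvalues are at most $1$, so $\Theta^{-1/2}H\Theta^{-1/2}\preceq\Pi_1+L^{-10}$. As $G\ll L$, this gives
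$$\|TG_M\|^2\le\langle G_M,EG_M\rangle+\|\Pi_1\Theta^{1/2}G_M\|^2+O(L^{-7}B^2).\tag{4.9}$$
Moreover, $\Pi_1(v,v)\le L^{20}\kappa^{-2}\sum_{v'}H(v,v')^2\le P^{O(1)}B^{-2}$. Hence $\Pi_1$ has rank at most $P^{O(1)}$.

Let $\Pi_2$ be the projection onto the eigenvectors of $TT^*$ with eigenvalue above $L^{-10}$. By (4.6) and (4.7), its rank is at most $P^{O(1)}$, and $\Pi_2(u,u)\le L^{10}\sum_vT(u,v)^2\le1/Z$. Since $(1-\Pi_2)T$ has norm at most $L^{-5}$,
$$\Big|\sum_uF_M(u)\,(TG_M)(u)\Big|\le\|\Pi_2F_M\|\,\|TG_M\|+O(L^{-2}rB^2).\tag{4.10}$$

Neither projection depends on $M$, and the exponents of $P$ above are absolute. So Lemma 4.8 applies to both once $C_0$ is large enough. By (4.5), all but $\lesssim D/P$ round lattices satisfy
$$\|\Pi_2F_M\|^2\lesssim\sum_u\nu(Mu),\qquad \|\Pi_1\Theta^{1/2}G_M\|^2\lesssim\sum_v\Theta(v)\nu(Mv).$$
Summed over round lattices, the right sides are $\lesssim Dr^2B^2\asymp r^2N$ and $\lesssim D\kappa B^2\asymp\kappa N$ respectively. By (4.6), the exceptional lattices contribute $\lesssim L^2\sqrt X/P$.

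Combining (4.9), (4.10) and Cauchy's inequality, we find that the round lattices contribute
$$\lesssim r\sqrt N\Big(\kappa N+\mathbb E'\sum_{\Lambda\text{ round}}|\langle G_M,EG_M\rangle|\Big)^{1/2}+\frac{\sqrt X}L .\tag{4.11}$$

**Step 5: the main term is small.** Cut the support of $G$ into squares of side $\sqrt NL^{-A_0}$, where $A_0$ is a large absolute constant. Regard the factor $WW_4/|k|$ in $E_q$ as a smooth function of $(\beta,\beta')=(Mv,Mv')$. It is at most $L^{o(1)}/K$, and it varies by at most $L^{-A_0+o(1)}/K$ on a product of two squares.

Replace it on each such product by its minimum there. It then still vanishes when $k=0$. The error is $L^{O(1)-A_0}B^2\ll B^2/L$ per lattice.

For each $e,f,\chi$ in $R_1$, the remaining kernel is $[q^3d\mid v\wedge v']\,\chi(v'/v)$, where $d=\operatorname{lcm}(e,f)$. This kernel is positive semidefinite. So we may bound the terms involving two different squares by those involving a single square, and then sum over all cyclic lattices of index $D$.

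Since $v'/v\equiv\beta'/\beta\pmod f$, that sum is $N^2\Phi(Dq^3d,\chi)/(Dq^3d)$, where $\Phi$ is formed with the restriction of $G$ to one square. Such a restriction still satisfies (A2) and (A3). As $KDq^3\asymp N$, Lemma 4.6 gives
$$\mathbb E'\sum_{\Lambda\text{ round}}|\langle G_M,EG_M\rangle|\ll N/L .$$
Thus (4.11) is $\lesssim\kappa^{1/2}\sqrt X$, and so it is $O(\sqrt X/\rho)$. ∎

## 5. From the bilinear condition to primes

### 5.1 Products of primes

**Lemma 5.1.** *Let $I_1,\dots,I_k\subset(\eta,1]$ be fixed intervals, with $k\le1/\eta$. Suppose that $I_1+\dots+I_j\subset[2/5+5\epsilon,\ 1/2-2\epsilon]$ for some $j<k$. Then*
$$\sum_{\substack{p_1,\dots,p_k\\ (\log p_i)/L\in I_i}}c_{p_1\cdots p_k}=\frac{\mathfrak S}L\int_{\substack{t_i\in I_i\\ t_1+\dots+t_k=1}}\frac{dt_1\cdots dt_{k-1}}{t_1\cdots t_k}+O_\eta\Big(\frac\epsilon L\Big).$$

*Proof.* Let $\pi_1(l)$ count the representations $l=p_1\cdots p_j$, and let $\pi_2(m)$ count the representations $m=p_{j+1}\cdots p_k$. Let $\varphi$ be the convolution of the functions $[t\in I_i]/t$ for $i\le j$. We compare $\pi_1$ with
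$$\pi_0(l)=\frac{C_w}L\,\varphi\Big(\frac{\log l}L\Big)[l\text{ is }w\text{-rough}],\qquad \frac1{C_w}=\operatorname*{Res}_{s=1}\zeta_{\mathbb K}(s)\prod_{p\le w}\prod_{\mathfrak p\mid p}\Big(1-\frac1{N\mathfrak p}\Big)\sim\prod_{p\le w}\Big(1-\frac1p\Big).$$

In $\sum\pi_2(m)\pi_0(l)c_{lm}$ we have $m\ll X^{3/5}$. The function $\varphi$ is Lipschitz apart from at most two jumps. So Lemma 3.3(2) and (C1) evaluate this sum as
$$\frac{\mathfrak S}L\sum_m\pi_2(m)\gamma(m)\,\varphi\Big(1-\frac{\log m}L\Big)+o(1/L).$$
Since $p\gamma(p)$ has mean $1$ over the primes, this gives the stated main term. It remains to show that
$$\sum_{l,m}\pi_2(m)\,(\pi_1-\pi_0)(l)\,c_{lm}\ll_\eta\epsilon/L .\tag{5.1}$$

Let $Q$ run over representatives of the proper classes of primitive forms of discriminant $-4ab$. Write $Q(\alpha,\beta)$ for the associated bilinear form, so that
$$Q(\alpha)Q(\beta)=Q(\alpha,\beta)^2+ab\,(\alpha\wedge\beta)^2 .$$
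Let $\gcd(l,2aby)=1$. The solutions of $ax^2+by^6=lm$ correspond bijectively to triples $(Q,\alpha,\beta)$, taken modulo proper automorphs of $Q$, with $\beta$ primitive and
$$\alpha\wedge\beta=y^3,\qquad Q(\beta)=l,\qquad Q(\alpha,\beta)=ax,\qquad Q(\alpha)=am .$$
To see this, move $\beta$ to $(1,0)$. Then $Q$ has coefficients $l,\ 2\theta,\ (\theta^2+ab)/l$. Necessarily $\theta\equiv-ax/y^3\pmod l$ and $\alpha=((ax+\theta y^3)/l,\,-y^3)$.

If $\gcd(x,y)=1$, then $\alpha$ is primitive. By Lemma 3.3(1), we may include all triples with $\alpha$ primitive, since each pair $x,y$ gives rise to $O(\tau(lm)^2)$ triples.

To deal with automorphs, insert a smooth function of the direction of $\beta$ whose translates under them sum to $1$ on $\{Q>0\}$. We choose it so that $Q(\beta)\asymp|\beta|^2$ on its support. Insert also a smooth dyadic partition $|\beta|^2\asymp N$. Then (4.1) holds, and $|\alpha|\ll r\sqrt N$.

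Detect the condition $a\mid Q(\alpha,\beta)$ by fixing $\alpha$ and $\beta$ modulo $|a|$. Expand the smooth weights, including $W_0(Q(\alpha,\beta)/a\sqrt X)$, in a Fourier series in $\alpha/r\sqrt N$ and $\beta/\sqrt N$. The coefficients decay rapidly, so frequencies above $L$ are negligible.

The left side of (5.1) is thereby $L^{-2}X^{-1/2}$ times a combination of sums $\sum_N\mathcal B(g)$, with absolutely summable coefficients. On primitive vectors, $F$ and $G$ are
$$L\,\pi_2(Q(\alpha)/a)\qquad\text{and}\qquad L\,(\pi_1-\pi_0)(Q(\beta)),$$
multiplied by bounded factors that are smooth or periodic. Axioms (A1) and (A2) are clear.

For (A3), write $Q$ as a norm form. If $Q(\beta)$ is positive and prime to $2ab$, it is the norm of an ideal $(\beta_1\omega_1+\beta_2\omega_2)\mathfrak c^{-1}$ of $\mathbb K$, with $\omega_1,\omega_2,\mathfrak c$ fixed. Outside a set of negligible density, $\pi_1(Q(\beta))$ counts the factorizations of this ideal into $j$ prime ideals of the prescribed sizes.

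Fix all but one of these prime ideals and apply (C5). For $\pi_0$, apply (C1). Both functions are found to be equidistributed in direction, and among the classes with $Q(\beta)$ prime to the modulus, with negligible error. By the choice of $C_w$, they have the same mean over ideals of norm near $l$, namely $\varphi(\log l/L)/(L\operatorname{Res}\zeta_{\mathbb K})$. Imprimitive $\beta$ with $Q(\beta)$ $w$-rough have density $O(1/w)$. Partial summation now gives (A3).

Corollary 4.2 proves (5.1). ∎

### 5.2 Proof of Theorem 1.1

We use a simple case of Harman's comparison method [Ha]. Let $n\asymp X$. Call $n$ *balanced* if it has a divisor in $[X^{2/5},X^{3/5}]$, and put
$$S(n)=\sum_{d\mid n,\ d\le\sqrt X}\mu(d).$$

Suppose that $n$ is not balanced. If it has a prime factor $p\le X^{1/5}$, then pairing $d$ with $dp$ shows that $S(n)=0$. Otherwise it has at most three prime factors, since with four or more the product of the two smallest would make it balanced.

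- If $n$ is prime, then $S(n)=1$.
- If $n$ has two prime factors, then $S(n)=0$.
- If $n$ has three, all are below $X^{2/5}$. Then $S(n)\le0$, and $S(n)=-2$ when they are distinct.

Consequently $\sum_pc_p\ge\Sigma_1-\Sigma_2$, where
$$\Sigma_1=\sum_{n\ X^\eta\text{-rough}}c_nS(n),\qquad \Sigma_2=\sum_{\substack{n\ X^\eta\text{-rough}\\ n\text{ balanced}}}c_nS(n).$$

Let $\Sigma_1'$ and $\Sigma_2'$ be the same sums for the sequence $c_n'=X^{-1}[X<n\le2X]$. By the list above and the prime number theorem,
$$L(\Sigma_1'-\Sigma_2')\to1-\frac13\int_{\substack{t_1+t_2+t_3=1\\ t_i<2/5}}\frac{dt_1\,dt_2}{t_1t_2t_3}\ \ge\ 1-\frac13\cdot\frac1{50}\cdot\frac{125}4=\frac{19}{24}.$$
Here we used that the triangle has area $1/50$, and that $t_1t_2t_3\ge4/125$ on it.

To evaluate $\Sigma_1$, open $S(n)$ and apply Lemma 3.3(2) and (C1), with level $X^{1/10}$. This gives
$$\Sigma_1=\prod_{p\le X^\eta}(1-\gamma(p))\Big(\sum_{\substack{d\le\sqrt X\\ d\ X^\eta\text{-rough}}}\mu(d)\gamma(d)+O(\eta^{-1}e^{-1/(10\eta)})\Big),$$
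with a constant independent of $\eta$ and $\epsilon$. The same formula holds for $\Sigma_1'$, with $1/d$ in place of $\gamma(d)$. The two sums over $d$ differ by $o(1)$, because $d$ has boundedly many prime factors and $p\gamma(p)$ has mean $1$. Hence
$$L(\Sigma_1-\mathfrak S\Sigma_1')\ll\eta^{-2}e^{-1/(10\eta)} .$$

In $\Sigma_2$ we have $S(n)\ll_\eta1$. By Lemma 3.3(3), we may sum over ordered factorizations $n=p_1\cdots p_k$, $k\le1/\eta$, with weight $1/k!$. Cut the range of the vector $((\log p_i)/L)_i$ into boxes of side $\epsilon_0$, where $\epsilon_0>5\epsilon$ is small. Call a box *critical* if some sum of coordinates comes within $\epsilon_0$ of $2/5$, $1/2$ or $3/5$ on it.

An integer $n$ in a critical box has an $X^\eta$-rough divisor of size $X^{2/5+O_\eta(\epsilon_0)}$ or $X^{1/2+O_\eta(\epsilon_0)}$. By Lemma 3.3(2) and the upper-bound sieve, such $n$ contribute $O_\eta(\epsilon_0/L)$.

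On any other box, $S(n)\,[n\text{ balanced}]$ is constant for square-free $n$. If the constant is non-zero, then Lemma 5.1 applies after reordering the primes.

All of this holds for $c'_n$ too, with $\mathfrak S$ replaced by $1$, by the prime number theorem. Therefore
$$L\sum_pc_p\ge\tfrac{19}{24}\mathfrak S-O(\eta^{-2}e^{-1/(10\eta)})-O_\eta(\epsilon_0)-O_\eta(\epsilon\,\epsilon_0^{-1/\eta}).$$
Choose $\eta$, then $\epsilon_0$, then $\epsilon$ small enough. We obtain $\sum_pc_p\gg1/L$. Since $c_p\le X^{-2/3+o(1)}$, at least $X^{2/3-o(1)}$ primes $p\asymp X$ have $c_p>0$. Rescaling $X$ by a constant completes the proof. ∎

## 6. Curves and fields

### 6.1 Proof of Corollary 1.2

Apply Theorem 1.1 with $(a,b)=(\pm27,64)$, and let $p=64y^6\pm27x^2>3$ be prime. Then $x$ is odd. Changing its sign if necessary, write $x=4k+1$. The curve
$$E:\ v^2+v=u^3\pm y^2u+k$$
has discriminant $\mp p$, and invariants $c_4=\mp48y^2$ and $c_6=-216x$. Since $p\nmid y$, its reduction at $p$ is multiplicative, and its conductor is $p$.

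The reduction is split exactly when $-c_6$ is a square modulo $p$. Hence $W(E)=\big(\frac{6x}p\big)$. Since $x\equiv1\pmod4$, quadratic reciprocity gives
$$\Big(\frac xp\Big)=\Big(\frac p{|x|}\Big)=\Big(\frac{64y^6}{|x|}\Big)=1 .$$
Moreover, $p\equiv1\pmod3$ and $p\equiv\pm3\pmod8$. So $\big(\frac2p\big)=-1$ and $\big(\frac3p\big)=\big(\frac{-1}p\big)=\mp1$. Thus $W(E)=\pm1$. ∎

For example, $y=x=1$ with the lower sign gives $v^2+v=u^3-u$, the curve of conductor $37$ and rank one.

### 6.2 Proof of Corollary 1.3

Apply Theorem 1.1 with $(a,b)=(\mp27,4)$, and let $p=4y^6\mp27x^2$ be prime. The polynomial $t^3\mp y^2t+x$ has discriminant $\pm p$. If it is reducible, it has an integer root $t\ll X^{1/6}$. This happens for only $O(X^{1/3})$ pairs $x,y$.

In all other cases it defines a cubic field, whose discriminant is $\pm p$ because $p$ is square-free. The normal closure of this field is an unramified cyclic cubic extension of $\mathbb Q(\sqrt{\pm p})$. By class field theory, $3$ divides the class number. ∎

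### 6.3 Final remarks

The exponent $2/3$ in Theorem 1.1 cannot be increased. We do not obtain an asymptotic formula, since the weight $g$ lives on integers with many prime factors and the range (4.1) supports only a lower-bound sieve. Corollary 1.2 shows that both root numbers occur infinitely often in prime conductor. It does not show that they occur equally often.
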